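\documentclass{amsart}
\usepackage{amssymb,mathtools,enumerate,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\bmu}{\pmb{\mu}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
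\newcommand{\fq}{\mathfrak q}
\newcommand{\bt}{\mathbf t}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\oH}{H}

\begin{document}

\title{Rational points of bounded height on GIT quotient stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use the root stack valuative criterion to define heights on GIT quotient stacks with positive dimensional stabilizers, and we prove an asymptotic formula of Batyrev--Manin--Malle type with an explicit leading constant. It holds over every number field, for all quotients of Picard rank one of a representation by a split reductive group whose non-stable locus has codimension at least two, and for an explicit range of heights. For each split simple group $G'$, we also prove Manin's asymptotic formula for $\bP(V)\git G'$ for all but finitely many irreducible representations $V$.
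\end{abstract}

\maketitle

\section{Introduction}

This paper establishes the following asymptotic formula for rational points on Artin stacks.

\begin{theorem}\label{thm:main}
Let $G$ be a split connected reductive group with one-dimensional center over a number field $K$. Let $V$ be a representation on which the central torus acts with positive weights, and suppose that $V\smallsetminus V^s$ has codimension at least two. Let $H$ be an anticanonical height on $\cX=[V^{ss}/G]$ whose raising function satisfies
\begin{equation}\label{eq:range}
c(\gamma)>1+\tfrac12\dim(G/G^\gamma)
\end{equation}
for every twisted sector $\gamma$. Then there is a thin set $Z$, independent of $H$, such that
\begin{equation}\label{eq:main}
\sum_{\substack{x\in\cX^s(K)\smallsetminus Z\\ H(x)\le B}}\frac1{|\Aut(x)|}\ \sim\ \frac{|\Pic G|}{N}\;\omega_H\big(\cX(\bA)^{\Br}\big)\,B\qquad (B\to\infty),
\end{equation}
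and the constant on the right is positive.
\end{theorem}

The sum runs over isomorphism classes of stable points, $N$ is the Fano index of $\cX$, and $\omega_H$ is a Tamagawa measure. A \emph{sector} is a conjugacy class of homomorphisms $\gamma\colon\bmu_r\to G$ fixing a semistable point, and $G^\gamma$ is the centralizer. The height $H$ is the anticanonical height on the good moduli space, multiplied by $q_v^{c(\gamma)}$ at each place $v$ where the point extends only over a root stack, with sector $\gamma$. Precise definitions are in Section~\ref{sec:local}.

Ellenberg, Satriano and Zureick-Brown \cite{ESZB} and Darda and Yasuda \cite{DY} defined heights on proper stacks with finite diagonal. Their counting conjectures contain those of Manin \cite{FMT} and Malle. Known cases include weighted projective stacks \cite{Darda} and split toric stacks \cite{DYtoric}. Most stacks produced by geometric invariant theory fall outside this framework, since strictly semistable points make them non-separated. Bejleri, Inchiostro and Satriano \cite{BIS} showed that rational points of such stacks still extend over root stacks, and proposed this as the starting point for a theory of heights. Theorem~\ref{thm:main} carries out this program for linear quotients. When $\cX$ is Deligne--Mumford, \eqref{eq:main} is the growth predicted in \cite[Conjecture 5.6]{DY}, and in general the constant has the shape proposed by Peyre \cite{Peyre}.

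A rational point of $\cX$ is a rational orbit in a twist of $V$. Bhargava's method \cite{Bhargava,BSW} counts such orbits in many coregular representations, with a separate analysis of the cusp for each one. We follow its outline: average over the group, cut off the cusp, and sieve. Two things allow us to treat an arbitrary $V$. First, a Jacobian computation shows that the part of the cusp which could affect the main term comes from a thin set (Lemma~\ref{lem:critical}). Second, our reduction theory is uniform over all torsors on all root stacks.

When $V$ is large, we can remove the restriction \eqref{eq:range}. This gives Manin's formula for the good moduli space itself, which is in general a singular variety.

\begin{theorem}\label{thm:main2}
Fix a split simple Lie algebra $\fg'$. For all but finitely many irreducible representations $V$ of $\fg'$, the following holds over every number field $K$. Let $G'\subset\GL(V)$ be the connected subgroup with Lie algebra $\fg'$ and let $G=\Gm\cdot G'$. Then there is a thin set for which \eqref{eq:main} holds for every raising function $c\ge0$. In particular, if $X=\bP(V)\git G'$ and $H$ is any anticanonical height on $X$, there is a thin set $Z\subset X(K)$ such that
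\[
\#\{x\in X(K)\smallsetminus Z: H(x)\le B\}\ \sim\ \frac{|\Pic G|}{N}\;\omega_H\big(\cX(\bA)^{\Br}\big)\,B .
\]
\end{theorem}

\begin{remark}
The analogy with \cite{DY} suggests that \eqref{eq:main} should hold whenever $c(\gamma)+\age_V(\gamma)>1+\frac12\dim(G/G^\gamma)$ on twisted sectors. We do not prove this for every $V$. We also do not treat quotients of higher Picard rank, or count strictly semistable $K$-points. Stable points with strictly semistable reduction are counted.
\end{remark}

Without removing any thin set, we have a quantitative Northcott property.

\begin{proposition}\label{prop:northcott}
Let $\cX$ be as in Theorem~\ref{thm:main}, and suppose only that $c>0$ on twisted sectors. Then the number of $x\in\cX^s(K)$ with $H(x)\le B$ is bounded by a polynomial in $B$.
\end{proposition}

\subsection{Applications}

\subsubsection{Heights attached to vector bundles}
In \cite{ESZB} the height of $x$ with respect to a vector bundle $\mathcal V$ is $-\deg\pi_*\bar x^*\mathcal V^\vee$. Here $\bar x$ extends $x$ over a root stack with coarse space map $\pi$. On an Artin stack $\bar x$ is not unique, so we take the minimum over all extensions. At the finitely many bad places we allow arbitrary bounded continuous local terms. Let $\operatorname{Ht}_V$ be the exponential of this height for the bundle on $\cX$ defined by $V$.

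\begin{corollary}\label{cor:eszb}
Let $\cX$ be as in Theorem~\ref{thm:main}. Suppose it satisfies the Reid--Tai inequality $\age_V(\gamma)-\age_\fg(\gamma)>1$ on all twisted sectors. Then \eqref{eq:main} holds for $H=\operatorname{Ht}_V$.
\end{corollary}

\subsubsection{Moduli of hypersurfaces}
Let $\cX_{k,d}$ be the stack of GIT semistable hypersurfaces of degree $d$ in $\bP^k$ modulo $\PGL_{k+1}$. Its $K$-points are hypersurfaces in Severi--Brauer varieties. Let $H_0$ be the anticanonical height on its good moduli space. Let $\mathfrak f(x)$ be the product of the norms of the primes, outside a fixed large finite set, at which $x$ has no semistable model.

\begin{corollary}\label{cor:hyp}
Suppose $k(d-2)>2$ and $\kappa>1+\binom{k+1}2$. Then \eqref{eq:main} holds on $\cX_{k,d}$ for $H=H_0\,\mathfrak f^{\kappa}$. Each class in $\Br(K)$ killed by $\gcd(d,k+1)$ is the class of the ambient Severi--Brauer variety for a positive proportion of the points counted.
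\end{corollary}

This covers all $d\ge3$ except binary cubics, binary quartics and plane cubics.

\subsection{Conventions}
Throughout, $K$, $G$ and $V$ are as in Theorem~\ref{thm:main}. Absolute values are normalized by the product formula and extended to $\overline K_v$. A finite place has residue field $\F_v$ of order $q_v$. We regard $G$ as a split group over $\Z$ with a fixed maximal torus $T$ and Borel subgroup, and we fix a $G$-stable lattice in each representation. Weights are counted with multiplicity.

Let $G'$ be the derived group, $z$ a central cocharacter with positive weights on $V$, and $\theta\colon G/G'\cong\Gm$ the isomorphism with $\theta(z)>0$. Semistability and stability refer to $G'$, and the origin is unstable. The good moduli space of $\cX$ is $X=\Proj K[V]^{G'}$, and the anticanonical bundle is $\det V=\theta^N$.

Put $\fa=X_*(T)_\R=\R z\oplus\fa'$, and write $\lambda'$ for the component of $\lambda$ in $\fa'=\ker\theta$. We identify $\fa$ with its dual by a rational Weyl-invariant inner product. For a standard parabolic $P$, the subspace $\fa_P$ is spanned by the central cocharacters of its Levi factor. The parabolic attached to $\lambda$ is $P(\lambda)$, and $V_{\lambda\ge a}$ is the sum of the weight spaces with $\chi(\lambda)\ge a$. We write $t^\pm=\max(\pm t,0)$.

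The twist of a $G$-scheme $Y$ by a torsor $\tau$ is $Y_\tau$, and $G_\tau=\Aut(\tau)$. Thus a point of $\cX$ over a field is a pair $(\tau,u)$ with $u\in V^{ss}_\tau$. A set of $K$-points is \emph{thin} if it is covered by the $K$-points of finitely many representable finite type morphisms from integral stacks, each either non-dominant or generically finite of degree at least two. Implied constants may depend on $K$, $G$, $V$, the height and any fixed auxiliary representation, but never on a torsor, a metric or a place.

\section{Torsors, sectors and heights}\label{sec:local}

\subsection{Extensions over root stacks}
Over an algebraically closed field, every homomorphism $\bmu_r\to G$ factors through a maximal torus \cite[Lemma 7.1]{MT}. So in any characteristic its conjugacy class is a Weyl orbit of elements $a\in X_*(T)\otimes\Q/\Z$.

\begin{definition}
A \emph{sector} is such a class $\gamma$ which fixes a semistable point. It is \emph{twisted} if it is nontrivial. For a representation $M$ we put $\age_M(\gamma)=\sum_\chi\{\chi(a)\}$, the sum of the fractional parts over the weights of $M$. We write $e(\gamma)=\age_\fg(\gamma)=\frac12\dim(G/G^\gamma)$. A \emph{raising function} is a function $c\ge0$ on sectors which vanishes on the trivial one.
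\end{definition}

Choose $f_i\in\Z[V]$ generating $\Q[V]^{G'}$, with $f_i(gu)=\theta(g)^{d_i}f_i(u)$ and $d_i>0$. Their non-vanishing loci define $V^{ss}$, and hence $\cX$, over $\Z$. Since $X$ is projective, \cite[Theorem 1.4]{BIS} gives a finite set of places $S$, containing the archimedean ones, with the following property: \emph{for $v\notin S$, every $K_v$-point of $\cX$ extends to a morphism $\sqrt[r]{\Spec\cO_v}\to\cX$ for some $r$.}

Let $\varpi$ be a uniformizer and $s^r=\varpi$. Given $\gamma\colon\bmu_r\to G$ over $\cO_v$, let $\tau_\gamma$ be the $G$-torsor over $K_v$ induced by $\Spec K_v(s)$. It has a tautological point $m_\gamma\in\tau_\gamma(K_v(s))$. This point identifies $Y_{\tau_\gamma}(K_v)$ with the set of $\bmu_r$-equivariant points of $Y(K_v(s))$. Let
\[
\Omega_\gamma\subset V_{\tau_\gamma}(K_v),\qquad U_\gamma\subset G_{\tau_\gamma}(K_v)
\]
be the compact open sets of equivariant points of $V^{ss}(\cO_v[s])$ and of $G(\cO_v[s])$.

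\begin{lemma}\label{lem:level}
Let $v\notin S$.
\begin{enumerate}[(1)]
\item Every morphism $\sqrt[r]{\Spec\cO_v}\to\cX$ is given by a pair $(\gamma,u)$ with $u\in\Omega_\gamma$. We may replace $\gamma$ by any homomorphism whose reduction is $G(\F_v)$-conjugate to that of $\gamma$.
\item Given a representation $M$, there is an integer $r$, independent of $v$, such that every $K_v$-point extends over $\sqrt[r]{\Spec\cO_v}$, and the minimum of $\age_M$ over all its extensions is attained there.
\end{enumerate}
\end{lemma}

\begin{proof}
A $G$-torsor on the root stack is an equivariant torsor over $\cO_v[s]$. Its closed fiber is trivial by Lang's theorem, so $\bmu_r$ acts there through a homomorphism to $G_{\F_v}$, well defined up to conjugacy. This lifts to $\cO_v$ by \cite[XI, 4.2]{SGA3}. Since $\bmu_r$ is linearly reductive and $G$ is smooth, an equivariant isomorphism of torsors modulo $s$ lifts to $\cO_v[s]$. This proves (1).

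For (2), start with any extension $(\gamma,u)$. Lifting a maximal torus of the special fiber of the smooth group $G^\gamma$ gives a maximal $\cO_v$-torus $T_1\subset G$ containing the image of $\gamma$. Frobenius acts on $X_*(T_1)$ by an element $w$ of the Weyl group. We may represent $\gamma$ by $a\in X_*(T_1)_\Q$ with $wa-a$ integral. Let $\Pi$ be the polytope of those $a_1\in a+X_*(T_1)_\R^w$ such that
\[
\lfloor\chi(a)\rfloor\le\chi(a_1)\le\lceil\chi(a)\rceil\quad\text{for all weights $\chi$ of }V\oplus M .
\]
It is bounded, as $G$ acts on $V$ with finite kernel.

Let $a_1=a+\nu$ be a rational point of $\Pi$, and put $u_1=\nu(\varpi)u$. This vector is equivariant for $a_1$ and defines the same $K_v$-point as $u$. Its $\chi$-component has valuation at least $\chi(a_1)-\lfloor\chi(a)\rfloor\ge0$. The reduction of $u$ has $\nu$-weight zero, and the reduction of $u_1$ differs from it by terms of negative $\nu$-weight. So the former is a limit of the orbit of the latter, and $u_1$ has semistable reduction. Thus $(a_1,u_1)$ is another extension.

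On $\Pi$ the function $\age_M$ is bounded above by an affine function which agrees with it at $a$. Hence some vertex has age at most $\age_M(a)$. A vertex is the unique solution of a linear system prescribing integer values for $wa_1-a_1$ and for some of the $\chi(a_1)$. Only finitely many coefficient matrices occur, so its denominator is bounded.
\end{proof}

\subsection{Heights and measures}
Fix $r$ as in Lemma~\ref{lem:level}(2). Enlarge $S$ so that $r$ is invertible outside $S$. We also require that over the $S$-integers, $V^s$ spreads out to the preimage of an open subscheme of $X$, with proper $G$-action and with complement of fiberwise codimension at least two in $V$.

For $v\notin S$, let $\cT_v$ be the set of $G(\F_v)$-conjugacy classes of homomorphisms $\bmu_r\to G_{\F_v}$ which are sectors. Fix a lift of each to $\cO_v$. The size of $\cT_v$ is bounded, by Lang's theorem and because $\pi_0(G^\gamma)$ is a subquotient of the Weyl group. Order $\cT_v$ by increasing $c$, with the trivial class first. The \emph{type} $\gamma_v(x)$ of $x\in\cX^s(K_v)$ is the first class which occurs in an extension of $x$. By properness of the action on $V^s$, it is locally constant on each $V^s_\tau(K_v)$.

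Put $\Phi_v(u)=\max_i|f_i(u)|_v^{N/d_i}$, so that $\Phi_v(gu)=|\det_V g|_v\Phi_v(u)$. A trivialization of the $\Gm$-torsor $\theta_*\tau$ transports $\Phi_v$ and the volume form $du$ to $V_\tau$. For $x=(\tau,u)\in\cX(K)$, the product $H_0(x)=\prod_v\Phi_v(u)\ge1$ is an anticanonical height of the image of $x$ in $X$.

\begin{definition}
An \emph{anticanonical height with raising function $c$} is a function
\[
H(x)=H_0(x)\prod_vh_v(x)
\]
on $\cX^s(K)$. For $v\notin S$ we take $h_v(x)=q_v^{c(\gamma_v(x))}$. For $v\in S$ we allow any function on isomorphism classes in $\cX^s(K_v)$ whose logarithm is bounded and continuous on each $V_\tau^s(K_v)$.
\end{definition}

If $Y$ is smooth over $\cO_v$, then the integral top forms on $Y$ define, through $m_\gamma$, a measure on $Y_{\tau_\gamma}(K_v)$. The next lemma is an instance of the orbifold formula of $p$-adic integration; compare \cite{GWZ}.

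\begin{lemma}\label{lem:volumes}
For $v\notin S$, $\gamma\in\cT_v$ and any standard parabolic $P$, we have
\[
\vol(U_\gamma)\gg q_v^{-e(\gamma)},\qquad \vol(\Omega_\gamma)\le q_v^{-\age_V(\gamma)},\qquad \vol\big((G/P)_{\tau_\gamma}(K_v)\big)\ll1 .
\]
\end{lemma}

\begin{proof}
An equivariant point of $Y(\cO_v[s])$ reduces to some $y\in Y^\gamma(\F_v)$. Choose \'etale coordinates at $y$ which are eigenvectors of weights $0\le j_i<r$. On the equivariant points over $y$, the $i$-th coordinate ranges over $s^{j_i}\cO_v$ if $j_i>0$ and over $\varpi\cO_v$ if $j_i=0$. Hence the equivariant integral points have total volume
\[
\sum_{y\in Y^\gamma(\F_v)}q_v^{-\dim_yY^\gamma-\age(T_yY)}.
\]
Apply this to $G$, $V^{ss}$ and $G/P$. For $G$ we use $|G^\gamma(\F_v)|\ge(q_v-1)^{\dim G^\gamma}$. For $G/P$, all points are integral by properness, and the fixed loci lie in finitely many families.
\end{proof}

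Let $\mu_v$ be the measure on $\cX^s(K_v)$ which, on the points with torsor $\tau$, is the quotient of $\Phi_v^{-1}|du|$ by the gauge measure $dg$ on $G_\tau(K_v)$. That is,
\[
\int\varphi\,\Phi_v^{-1}|du|=\iint\varphi(g^{-1}u)\,dg\,d\mu_v .
\]
Put $l_v=1-q_v^{-1}$ for finite $v$ and $l_v=1$ otherwise, and define
\[
\omega_H=\operatorname{Res}_{s=1}\zeta_K(s)\;|d_K|^{-\dim\cX/2}\prod_v l_v\,h_v^{-1}\mu_v .
\]
If $u\in V^s(\cO_v)$ and $g^{-1}u\in V^{ss}(\cO_v)$, then $g\in G(\cO_v)$ by properness. So the points of trivial type contribute $1+O(q_v^{-2})$ to the factor at $v$. By Lemma~\ref{lem:volumes}, those of type $\gamma$ contribute $O(q_v^{e(\gamma)-\age_V(\gamma)-c(\gamma)})$. The product therefore converges if $c+\age_V-e>1$ on twisted sectors.

We use two global facts, due to Sansuc, Kottwitz and Chernousov \cite{Sansuc,Kot84,Kot86,Kot88,Chernousov}. First, there are local invariants $\oH^1(K_v,G)\to\Pic(G)^\vee$, and because $G$ is split, $\oH^1(K,G)$ maps bijectively to the set of families of local torsors, almost all trivial, whose invariants sum to zero. We let $\cX(\bA)^{\Br}\subset\prod_v\cX^s(K_v)$ be the set of points whose torsors form such a family. Second, every inner form of a split reductive group $L$ has Tamagawa number $|\Pic L|$.

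At the places of $S$, the following lemma replaces the valuative criterion.

\begin{lemma}\label{lem:compact}
For any place $v$ and any torsor $\tau$ over $K_v$, some compact subset of $V_\tau^{ss}(K_v)$ meets every $G_\tau(K_v)$-orbit in $V_\tau^{ss}(K_v)$.
\end{lemma}

\begin{proof}
Choose a continuous proper function $p$ on $V_\tau(K_v)$, positive away from $0$, with $p(z(t)u)=|t|_vp(u)$. Let $\bar p(u)$ be the infimum of $p$ on the $G'_\tau(K_v)$-orbit of $u$. It is upper semicontinuous and positive at semistable points. It vanishes at unstable points, since these are driven to $0$ by a cocharacter defined over $K_v$ \cite{Kempf}. So $\{p\le C,\ \bar p\ge1\}$ is a compact subset of $V^{ss}_\tau(K_v)$. Scaling by $z$ shows that it meets every orbit when $C$ is large.
\end{proof}

\section{Preliminary estimates}\label{sec:estimates}

In this section we bound the number of short vectors in a twist of $V$, uniformly in the torsor.

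\subsection{The canonical reduction}
Let $G_v^c\subset G(\overline K_v)$ be the group of integral points if $v$ is finite, and the standard compact form otherwise. Give each representation $G_v^c$-invariant norms over $\overline K_v$, using its lattice at the finite places. Distinct weight spaces are orthogonal.

A \emph{metric} on a torsor $\tau$ over $K$ is a family $m=(m_v)$ with $m_v\in\tau(\overline K_v)/G_v^c$, integral for almost all $v$ with respect to some model of $\tau$. It gives norms $\|w\|_v=\|m_v^{-1}w\|$ on each $M_\tau$. A subspace $W\subset M_\tau(K)$ with basis $w_i$ then has degree
\[
\deg W=-\sum_v\log\|w_1\wedge\dots\wedge w_k\|_v .
\]
Write $\deg(m)=\deg V_\tau$. The group $G_\tau(\bA)$ acts on metrics, and $\deg(gm)=\deg(m)+N\log|\theta(g)|$.

Let $\tau_P\subset\tau$ be a reduction to a standard parabolic, possibly $G$. By the Iwasawa decomposition we may take $m_v\in\tau_P(\overline K_v)$. So for each character $\chi$ of $P$ the line $\chi_*\tau_P$ has a degree. Define $\lambda(\tau_P)\in\fa_P$ by $\chi(\lambda(\tau_P))=\deg\chi_*\tau_P$. The following is a version of the canonical reduction of Stuhler and Behrend \cite{Stuhler,Behrend}.

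\begin{proposition}\label{prop:HN}
Each metrized torsor has a reduction $\tau_P$ such that $\lambda=\lambda(\tau_P)$ is dominant, $P=P(\lambda)$, and
\[
(\beta,\lambda(\tau_Q))\le(\beta,\lambda)
\]
for all reductions $\tau_Q$ and all dominant $\beta\in\fa_Q$. If $\tau_Q\subset\tau_P$, it is enough that $\beta$ be dominant for the Levi factor of $P$.
\end{proposition}

\begin{proof}
For a pair $y=(\tau_Q,\beta)$ with $\beta\in\fa_Q$ dominant, put $D(y)=(\beta,\lambda(\tau_Q))$. Up to a central term, this is a nonnegative combination of degrees of reductions to maximal parabolics. By Northcott's theorem on the varieties $(G/Q)_\tau$, only finitely many of those reductions have degree above a given bound. Hence $D(y)-|\beta|^2/2$ attains its maximum at some $y_0=(\tau_P,\lambda)$, where we take $P=P(\lambda)$. Varying $\lambda$ in $\fa_P$ gives $\lambda=\lambda(\tau_P)$.

Two parabolic $K$-subgroups of $G_\tau$ contain a common maximal split torus $A$. So $y$ and $y_0$ can be viewed as real cocharacters of $A$. We claim that $D$ is concave on $X_*(A)_\R$. To check this we may extend $K$, and assume that $\tau$ is trivial and $A\subset T$. For a Borel subgroup $B_1\supset T$, write $m_v=ntk$ in the corresponding Iwasawa decomposition, and put $a_v(B_1)=\log|t|_v\in\fa$. Then $D(y)=\sum_v(y,a_v(B_1))$ whenever $y$ is dominant for $B_1$. If $w$ is an extremal weight vector of weight $\chi$, then $\|m_v^{-1}w\|\ge|\chi(t)|_v^{-1}\|w\|$, with equality if $\chi$ is dominant for $B_1$. Hence $D(y)=\sum_v\min_{B_1}(y,a_v(B_1))$, which is concave.

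It follows that $D(y_0+ty)\ge D(y_0)+tD(y)$ for $t>0$. Maximality gives $D(y)\le(y,y_0)\le(\beta,\lambda)$, because the inner product of two Weyl orbits is largest at their dominant members. For the last statement, apply this inequality to $\lambda+t\beta$, which is dominant for small $t>0$, and use $(\lambda,\lambda(\tau_Q))=|\lambda|^2$.
\end{proof}

From now on $P$ and $\lambda$ are those of Proposition~\ref{prop:HN}. Fix $R\ge 1$, and call $u\in V_\tau(K)$ \emph{short} if $\|u\|_v\le1$ for $v\notin S$ and $\|u\|_v\le R$ for $v\in S$. The next proof adapts the argument of Ramanan and Ramanathan \cite{RR}; see \cite{Bost,Gasbarri} for earlier arithmetic uses of invariant theory of this kind.

\begin{proposition}\label{prop:RR}
\leavevmode
\begin{enumerate}[(1)]
\item If $M$ is a representation and $0\ne w\in M_\tau(K)$, then $\deg(Kw)\le\max_\chi\chi(\lambda)+O(1)$, where $\chi$ runs over the weights of $M$.
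\item There is a constant $C_0\ge 0$ such that every short vector lies in $(V_{\lambda\ge-C_0})_{\tau_P}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use the instability stratification of $\bP(M)$ \cite[\S\S12--13]{Kirwan}, which is defined over $\Q$. It has finitely many strata $G\times^QY_\beta^{ss}$. Here $\beta$ is a dominant rational point in the convex hull of the weights, $Q=P(\beta)$, and $Y^{ss}_\beta$ is open in the projective space of $M_{\beta\ge|\beta|^2}$. Moreover $Y_\beta^{ss}$ is covered by the non-vanishing loci of finitely many forms $F$ on this subspace, satisfying $F(qw)=(k\beta)(q)F(w)$ for $q\in Q$, where $k=\deg F>0$.

Thus $w$ determines a reduction $\tau_Q$ and a nonzero element $F(w)$ of the line $(k\beta)_*\tau_Q$. We have $\|F(w)\|_v\le C_v\|w\|_v^k$, where $C_v$ depends only on $F$ and equals $1$ for almost all $v$. Therefore
\[
\deg(Kw)\le(\beta,\lambda(\tau_Q))+O(1)\le(\beta,\lambda)+O(1),
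\]
which proves (1).

For (2), let $u\neq0$ be short, and take $a$ maximal with $u\in(V_{\lambda\ge a})_{\tau_P}$. The image of $u$ in the twist of $V_{\lambda=a}$ is nonzero and has no larger norms, so it spans a line of degree at least $-O(1)$. Now $V_{\lambda=a}$ is one of finitely many representations of a Levi factor $L$. By the last part of Proposition~\ref{prop:HN}, the proof of (1) applies to $L$, and it bounds this degree by $a+O(1)$.
\end{proof}

\subsection{The thin set}
Let $2\rho$ be the sum of the positive roots. For dominant $\xi\in\fa$ put
\[
\Delta(\xi)=2\rho(\xi)-\sum_\chi\chi(\xi)^-,
\]
summing over the weights of $V$. Call $\xi$ \emph{critical} if it is rational, $\xi'\ne0$ and $\Delta(\xi)\le0$. Let $Z$ be the set of points of $\cX(K)$ which lift to $[V_{\xi\ge0}/P(\xi)]$ for some critical $\xi$. Only finitely many such stacks occur, so the next lemma shows that $Z$ is thin.

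\begin{lemma}\label{lem:critical}
Let $\xi$ be critical, $Q=P(\xi)$ and $W=V_{\xi\ge0}$. Then $f\colon G\times^QW\to V$ is either non-dominant or generically finite of degree at least two.
\end{lemma}

\begin{proof}
We may assume that $\xi$ is a cocharacter and that $f$ is dominant. Write $\xi=bz+\xi'$. Then $b>0$, since otherwise $W\subset V_{\xi'\ge0}$ would contain no stable point.

For general $w\in W$, the map $\fg/\operatorname{Lie}Q\to V/W$ given by the action on $w$ is surjective. Write it in bases of weight vectors. Some maximal minor $J$ is then a nonzero polynomial on $W$. If its columns are indexed by the set of roots $I$, then $J(\xi(t)w)=t^\delta J(w)$, where
\[
\delta=-\sum_{\alpha\in I}\alpha(\xi)-\sum_\chi\chi(\xi)^-\le\Delta(\xi)\le0 .
\]
But $\delta\ge0$, since $\xi$ has nonnegative weights on $W$. So $\delta=0$, and $I$ consists of all the roots of $\fg/\operatorname{Lie}Q$. Thus $f$ is generically finite with Jacobian $J$. Choose $w$ with $J(w)\ne0$ and put $w_0=\lim_{t\to0}\xi(t)w$. Then $J(w_0)=J(w)$, so $f$ is \'etale at $(1,w_0)$.

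Suppose that $f$ is birational. As it is proper, Zariski's main theorem shows that it is an isomorphism over a neighborhood of $w_0$. We obtain an equivariant rational map $V\dashrightarrow G/Q$ which is defined at $w_0$ and sends it to the base point. Embed $G/Q$ in $\bP(M)$, where $M$ is an irreducible representation of the adjoint group. Its highest weight $\chi_0$ satisfies $\chi_0(\xi)>0$. The rational map is given by a polynomial map $F\colon V\to M$ with coprime coordinates, and $F(w_0)$ is a nonzero highest weight vector. Since $F$ is unique up to a scalar, $F(gu)=\psi(g)gF(u)$ for a character $\psi$ of $G$. As $F$ is polynomial, $\psi(z)\ge0$, and so $\psi(\xi)=b\psi(z)\ge0$. Now
\[
F(w_0)=F(\xi(t)w_0)=t^{\psi(\xi)+\chi_0(\xi)}F(w_0)
\]
with a positive exponent, which is absurd.
\end{proof}

\begin{lemma}\label{lem:slack}
There is $\epsilon>0$ such that, if some short semistable vector defines a point outside $Z$, then $\Delta(\lambda)\ge\epsilon|\lambda'|-O(1)$.
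\end{lemma}

\begin{proof}
Let $I$ be the nonempty set of weights with $\chi(\lambda)\ge-C_0$. Let $\cC$ be the rational polyhedral cone of dominant $\xi\in\fa_P$ with $\chi(\xi)\ge0$ for $\chi\in I$ and $\chi(\xi)\le0$ for $\chi\notin I$. Finitely many such cones occur. Since $\lambda$ satisfies the defining inequalities up to $C_0$, it lies at bounded distance from $\cC$.

For $\xi\in\cC$ we have $P\subset P(\xi)$ and $V_{\lambda\ge-C_0}\subset V_{\xi\ge0}$. By Proposition~\ref{prop:RR}(2) our point lifts to $[V_{\xi\ge0}/P(\xi)]$, so $\xi$ is not critical. Hence $\Delta$ is positive on the noncentral rational generators of $\cC$. The central generators are nonnegative multiples of $z$, where $\Delta$ vanishes. As $\Delta$ is linear on $\cC$, we get $\Delta(\xi)\ge\epsilon|\xi'|$ there. Finally, $\Delta$ is Lipschitz.
\end{proof}

\subsection{Counting short vectors}
With $\epsilon$ as in Lemma~\ref{lem:slack}, define
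\[
E(m)=\sum_{Q}\sum_{\tau_Q}\exp\big(2\rho(\lambda(\tau_Q))-\epsilon|\lambda(\tau_Q)'|\big),
\]
summing over all standard parabolics, including $G$, and all reductions. This function is invariant under $G_\tau(K)$ and under $z(\bA^\times)$. For a subspace $W\subset V_\tau(K)$ and a finite place $v$, let $\delta_v(W)\le1$ be the norm of the exterior product of an $\cO_v$-basis of the unit ball of $W\otimes K_v$.

\begin{proposition}\label{prop:count}
Let $\cS$ be a nonempty set of short semistable vectors, and let $W$ be its span.
\begin{enumerate}[(1)]
\item We have $|\cS|\ll e^{\deg W}\prod_{v\notin S}\delta_v(W)$.
\item Up to $O(1)$, $\deg W$ is at most the sum of the $\dim W$ largest of the numbers $\chi(\lambda)$.
\item If $\cS$ avoids $Z$, then $|\cS|\ll\exp\big(\sum_\chi\chi(\lambda)^+\big)\ll e^{\deg(m)}E(m)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The conditions at the finite places define a lattice in $W\otimes_\Q\R$, and those at infinity define a symmetric convex body. A bounded multiple of this body contains the products of $\cS$ with a basis of $\cO_K$, hence a spanning set of lattice points. The number of lattice points in such a body is at most a constant, depending only on the dimension, times its volume divided by the covolume. This ratio is comparable to the adelic volume of the product of the unit balls. That volume is $e^{\deg W}\prod_v\delta_v(W)$ up to a constant, where $\delta_v\le1$ is defined at infinity using an orthonormal basis. This proves (1).

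Part (2) is Proposition~\ref{prop:RR}(1) for an exterior power of $V$. For (3), use Lemma~\ref{lem:slack} and the identity
\[
\sum_\chi\chi(\lambda)^+=\deg(m)+2\rho(\lambda)-\Delta(\lambda).\qedhere
\]
\end{proof}

A \emph{global type} is a family $\bt=(\gamma_v)_{v\notin S}$ with $\gamma_v\in\cT_v$, where $\gamma_v$ is twisted exactly on a finite set $\Sigma$. Put $\fq=\prod_{v\in\Sigma}q_v$. We say that $\tau$ is \emph{compatible} with $\bt$ if $\tau_{K_v}\cong\tau_{\gamma_v}$ for all $v\notin S$. Fixing such isomorphisms, integral for almost all $v$, we get a metric $m_\bt$ with components $m_{\gamma_v}$. At $v\in S$ we use a base point chosen once and for all on each of the finitely many local torsors.

\begin{lemma}\label{lem:mass}
Let $[G_\tau]^1=G_\tau(K)\backslash\{g\in G_\tau(\bA):|\theta(g)|=1\}$, with its Tamagawa measure. There is a constant $C$ such that $\int_{[G_\tau]^1}E(gm_\bt)\,dg\ll C^{|\Sigma|}$.
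\end{lemma}

\begin{proof}
Fix $Q$ for which a reduction $\tau_Q$ exists. Let $Q_\tau\subset G_\tau$ be its stabilizer and $Y=(G/Q)_\tau$. The group $G_\tau$ acts transitively on the points of $Y$ over $K$ and over each $K_v$. So the terms belonging to $Q$ unfold to an integral modulo $Q_\tau(K)$.

Replacing $g$ by $qg$ with $q\in Q_\tau(\bA)$ adds $\log|\chi(q)|$ to $\chi(\lambda(\tau_Q))$. Thus $e^{2\rho(\lambda(\tau_Q))}$ transforms by the modulus character of $Q_\tau(\bA)$. It is the product of the inverse norms of a generator of the canonical line of $Y$ at $\tau_Q$. Integrating first over $Q_\tau(K)\backslash Q_\tau(\bA)$, we therefore obtain a constant, depending only on $K$ and $Q$, times
\[
|\Pic L|\cdot\int_{\fa_Q\cap\fa'}e^{-\epsilon|\nu|}\,d\nu\cdot\prod_vl_v^{\dim\fa_Q-1}\vol(Y(K_v)).
\]
Here $|\Pic L|$ is the Tamagawa number of the Levi factor, and the volumes are those defined by $m_\bt$. The factor at $v\notin S\cup\Sigma$ is $1+O(q_v^{-2})$ by the Bruhat decomposition. At $v\in\Sigma$ it is bounded by Lemma~\ref{lem:volumes}. At $v\in S$ it takes finitely many values.
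\end{proof}

\section{The case of large representations}\label{sec:large}

In this section $G=\Gm\cdot G'\subset\GL(V)$ is as in Theorem~\ref{thm:main2}, and $z$ acts with weight one. We improve Proposition~\ref{prop:count}(3) by a large power of $\fq$. Let $n=\dim V$, and let $d$ be the length of the highest weight on $\fa'$ for a fixed inner product. Thus $|\chi(\nu)|\le d|\nu|$ for $\nu\in\fa'$, and $d\to\infty$ as $n\to\infty$, with $d/n$ bounded. The positive constants $\eta,\eta_1,\dots$, and the meaning of ``$n$ large'', depend only on $\fg'$.

\begin{lemma}\label{lem:spread}
\leavevmode
\begin{enumerate}[(1)]
\item For each $\delta>0$ there is $\delta'>0$ such that, for $n$ large in terms of $\delta$ and $0\ne\nu\in\fa'$, any interval of length $\delta'd|\nu|$ contains $\chi(\nu)$ for at most $\delta n$ weights.
\end{enumerate}
Moreover, there is $\eta>0$ such that the following hold for $n$ large.
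\begin{enumerate}[(1)]
\setcounter{enumi}{1}
\item For $0\neq\nu\in\fa'$, at least $\eta n$ weights satisfy $\chi(\nu)\le-\eta d|\nu|$.
\item For every twisted sector $a$, at least $\eta n$ weights satisfy $\{\chi(a)\}\ge\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a sequence of representations with $d\to\infty$ whose highest weights, divided by $d$, converge to $\Lambda$. By Kirillov's character formula, the distribution of $\chi/d$ converges to the projection of the invariant probability measure on the compact coadjoint orbit of $\Lambda$; see \cite{Heckman}. As $\fg'$ is simple, a nonzero linear function is nonconstant on this connected analytic manifold. So the limit gives measure zero to each affine hyperplane, and (1) follows by compactness.

By (1), at least half of the weights have $|\chi(\nu)|\ge\eta_1d|\nu|$. Since $\sum\chi(\nu)=0$, we get $\sum\chi(\nu)^-\ge\eta_1nd|\nu|/4$. Each term is at most $d|\nu|$, which gives (2).

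For (3), write $\langle t\rangle$ for the distance from $t$ to $\Z$, and let $\eta_2$ be small. Suppose first that $\langle\alpha(a)\rangle<\eta_2/d$ for all roots. Then there is $\nu\in\fa'$ with $d|\nu|<1/4$ and $\alpha(\nu)\equiv\alpha(a)$ modulo $\Z$ for all roots. Hence $\chi(a)\equiv b+\chi(\nu)$ for a constant $b$. All weights fixed by $a$ then take the same value on $\nu$. This value is zero, because $a$ fixes a semistable point. So $b\equiv0$, and $\nu\ne0$ as $V$ is faithful. Now (2) provides the required weights, with $\{\chi(a)\}>3/4$.

Suppose instead that $t=\langle\alpha(a)\rangle\ge\eta_2/d$ for some root $\alpha$. By (1) applied to the coroot, at least half of the weights lie in $\alpha$-strings of length $\ell\ge\eta_3d\ge2$. For such a string let $j=\min(\lfloor\ell/2\rfloor,\lfloor1/(2t)\rfloor)$. Then
\[
\langle j\alpha(a)\rangle=jt\ge\min(\ell t/3,1/4)\ge\eta_4 .
\]
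The string contains at least $\ell/2$ pairs of weights differing by $j\alpha$. One member of each pair has $\langle\chi(a)\rangle\ge\eta_4/2$. So at least $\ell/4$ weights of the string do.
\end{proof}

By (2) and the Hilbert--Mumford criterion, $V\smallsetminus V^s$ has codimension at least $\eta n-\dim G$. So our standing assumptions hold for $n$ large. By (3), $\age_V\ge\eta^2n$ on twisted sectors, so $\omega_H$ converges for all $c\ge0$. For a twisted sector $a$, let $V_a$ be the sum of the weight spaces with $\{\chi(a)\}<\eta$.

\begin{lemma}\label{lem:covariant}
Let $k=\lceil\sqrt n\rceil$. For $n$ large there is a nonzero quotient representation $M$ of $\Sym^kV$ such that the map $\phi\colon V\to M$, $u\mapsto u^k$, vanishes on $G\cdot V_a$ for every twisted sector $a$.
\end{lemma}

\begin{proof}
We may represent $a$ in a bounded region of $\fa$. There $V_a$ is determined by the position of $a$ relative to $O(nd)$ hyperplanes. So the number of subspaces $V_a$ is bounded by a polynomial in $n$ depending only on $\fg'$. By Weyl's dimension formula, the same is true of the dimension of the space $\mathcal A\subset\Q[G']$ of matrix coefficients of $\Sym^kV$, since all highest weights involved have length at most $kd$. On the other hand,
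\[
\frac{\dim\Sym^kV_a}{\dim\Sym^kV}=\prod_{i<k}\frac{\dim V_a+i}{n+i}\le(1-\eta/2)^k .
\]
Hence the linear map
\[
\Sym^kV^\vee\to\bigoplus_{V_a}\mathcal A\otimes\Sym^kV_a^\vee,\qquad F\mapsto\big((g,u)\mapsto F(gu)\big),
\]
has a nonzero kernel for $n$ large. Let $M$ be the dual of this kernel.
\end{proof}

Let $Z_1$ be the union of $Z$, the points where $\phi=0$, and the points of those sets $G\cdot V_{\xi\ge t}$ which are not dense. It is thin.

\begin{proposition}\label{prop:large}
There is $\eta_0>0$ such that the following holds for $n$ large. For every global type $\bt$, compatible torsor $\tau$ and metric $m=gm_\bt$, the number of short semistable vectors outside $Z_1$ is
\[
\ll\fq^{-\eta_0\sqrt n}\,e^{\deg(m)}E(m).
\]
\end{proposition}

\begin{proof}
Let $\cS$ be the set of these vectors, which we may assume is nonempty, and let $W$ be its span. Write $\lambda=(b-C_0)z+\nu$ with $\nu\in\fa'$. By Proposition~\ref{prop:RR}(2) and the definition of $Z_1$, the set $G\cdot V_{\lambda\ge-C_0}$ is dense. So at most $\dim G$ weights have $b+\chi(\nu)<0$. Lemma~\ref{lem:spread}(2) gives $b\ge\eta d|\nu|$, and hence $\max\chi(\lambda)\le(1+\eta^{-1})b$.

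Let $u\in\cS$ and $v\in\Sigma$. The vector $m_v^{-1}u$ is integral and equivariant, so its component of $\gamma_v$-weight $j$ is divisible by $s^j$. It is therefore within $q_v^{-\eta}$ of an integral point of $G\cdot V_a$, where $a$ is the class of $\gamma_v$. Thus $\|\phi(u)\|_v\le C_vq_v^{-\eta}$, where $C_v$ depends only on $\phi$ and is $1$ for almost all $v$. Since $\phi(u)\ne0$, Proposition~\ref{prop:RR}(1) gives
\begin{equation}\label{eq:conductor}
\eta\log\fq\le\deg(K\phi(u))+O(1)\le k(1+\eta^{-1})b+O(1).
\end{equation}
If $b=0$, then $\fq$ is bounded and Proposition~\ref{prop:count}(3) suffices. So assume $b>0$.

Suppose first that $W$ has codimension less than $\eta n/2$. At $v\in\Sigma$, write a basis of the unit ball of $W\otimes K_v$ in eigencoordinates for $\gamma_v$. By Lemma~\ref{lem:spread}(3), every maximal minor involves at least $\eta n/2$ rows whose entries have absolute value at most $q_v^{-\eta}$. So $\delta_v(W)\le q_v^{-\eta^2n/2}$, and we conclude by Proposition~\ref{prop:count}.

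Suppose now that $W$ has codimension at least $\eta n/2$. For a small $\eta_5<1/2$, at most $\eta n/4$ weights satisfy $b+\chi(\nu)\le\eta_5b$. Indeed, there are none if $d|\nu|\le b/2$. Otherwise, for all but $\dim G$ of them, $\chi(\nu)$ lies in an interval of length $2\eta_5d|\nu|$, and Lemma~\ref{lem:spread}(1) applies. So among the weights omitted in Proposition~\ref{prop:count}(2), at least $\eta n/4$ have $\chi(\lambda)\ge\eta_5b-C_0$. Therefore
\[
\deg W\le\sum_\chi\chi(\lambda)^+-\tfrac14\eta\eta_5nb+O(1).
\]
By \eqref{eq:conductor} the subtracted term is at least $\eta_0\sqrt n\log\fq-O(1)$, for a suitable $\eta_0$. We conclude again by Proposition~\ref{prop:count}.
\end{proof}

\section{Proofs of the main theorems and applications}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Each point of $\cX^s(K)$ has a global type $\bt$ and a compatible torsor $\tau$. By the Hasse principle, the number of $\tau$ compatible with a given $\bt$ is bounded. Let $\mathcal N_{\tau,\bt}(B)$ be the part of the sum in \eqref{eq:main} with these data. Let $\cX_{\tau,\bt}\subset\cX(\bA)^{\Br}$ be the set of adelic points with the same local torsors and types. Since $\omega_H$ converges, these sets partition $\cX(\bA)^{\Br}$ up to a null set.

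\emph{Step 1: unfolding.} Factor the Tamagawa measure of $G_\tau(\bA)$ so that at each finite place it is $l_v^{-1}$ times the gauge measure. For $v\notin S$, let $\varphi_v$ be the indicator function of the stable points of $\Omega_{\gamma_v}$ of type $\gamma_v$. For $v\in S$, let $0\le\varphi_v\le1$ be continuous with compact support in $V_\tau^{ss}(K_v)$, and equal to $1$ near the set of Lemma~\ref{lem:compact}. We choose it once for each local torsor, and take $R$ so that all these supports lie in the ball of radius $R$. For stable $u$ with $\varphi_v(u)\neq0$ put
\[
f_v(u)=\varphi_v(u)\Big/\int_{G_\tau(K_v)}\varphi_v(g^{-1}u)\,dg,
\]
and put $f_v(u)=0$ otherwise. By properness $f_v$ is continuous on the stable locus. It is bounded for $v\in S$, and $f_v\le\vol(U_{\gamma_v})^{-1}$ for $v\notin S$. For $v\notin S\cup\Sigma$ this bound is $1+O(q_v^{-2})$, and it is attained on $V^s(\cO_v)$. By Lemma~\ref{lem:volumes}, the product $f=\prod f_v$ satisfies
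\begin{equation}\label{eq:sup}
f\ll C^{|\Sigma|}\prod_{v\in\Sigma}q_v^{e(\gamma_v)} .
\end{equation}

Write $m_\bt=(m_v)$, and put
\[
y(g)=e^{\deg(gm_\bt)},\qquad q^c=\prod_{v\in\Sigma}q_v^{c(\gamma_v)},\qquad \Psi(u)=\prod_{v\in S}\Phi_v(m_v^{-1}u_v)h_v(u_v).
\]
On the support of $f$ we have $\Psi\asymp1$. If $u\in V_\tau(K)$ and $f(g^{-1}u)\ne0$, then $u$ is short for $gm_\bt$, and $H(\tau,u)=q^c\,y(g)\Psi(g^{-1}u)$. The integral of $f(g^{-1}u)$ over $G_\tau(\bA)$ is $1$ if $u$ is stable of type $\bt$, and $0$ otherwise. Hence
\begin{equation}\label{eq:unfold}
\mathcal N_{\tau,\bt}(B)=\int_{G_\tau(K)\backslash G_\tau(\bA)}\ \sum_{u\in V^s_\tau(K)\smallsetminus Z}f(g^{-1}u)\,\mathbf 1\big[q^cy(g)\Psi(g^{-1}u)\le B\big]\,dg .
\end{equation}
Write $g=z(t)g_1$, with $g_1\in[G_\tau]^1$ and with $t>0$ embedded diagonally at infinity. Then $dg=dg_1\,dy/(Ny)$.

\emph{Step 2: domination.} The integrand vanishes unless $y\ll B/q^c$. By \eqref{eq:sup} and Proposition~\ref{prop:count}(3), it is
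\[
\ll C^{|\Sigma|}\prod_{v\in\Sigma}q_v^{e(\gamma_v)}\cdot y\,E(g_1m_\bt).
\]
After increasing $C$, Lemma~\ref{lem:mass} gives
\begin{equation}\label{eq:tail}
\frac{\mathcal N_{\tau,\bt}(B)}B\ll\prod_{v\in\Sigma}Cq_v^{e(\gamma_v)-c(\gamma_v)} .
\end{equation}
Only finitely many sectors have order dividing $r$, and $|\cT_v|$ is bounded. So by \eqref{eq:range} the right side is summable over $(\tau,\bt)$. It remains to find the limit of each term.

\emph{Step 3: the limit.} Fix $g_1$ and $w>0$, put $y=wB$, and let $F_w=f\cdot\mathbf 1[q^cw\Psi\le1]$. We claim that for all but countably many $w$,
\begin{equation}\label{eq:equi}
\lim_{B\to\infty}\frac1y\sum_{u\in V_\tau(K)\smallsetminus Z}F_w(g^{-1}u)=e^{-\deg(m_\bt)}\int_{V_\tau(\bA)}F_w\,du,
\end{equation}
where $V_\tau(K)$ has covolume one.

Choose a large finite set of places $S'$, and for $v\notin S'$ replace $f_v$ by the indicator function of $V(\cO_v)$. The factor at $S'$ is bounded, compactly supported and, for all but countably many $w$, continuous almost everywhere. Since $z(t)$ expands every direction, counting lattice points in congruence classes gives \eqref{eq:equi} for the modified function, summed over all of $V_\tau(K)$.

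The modification changes $F_w$ by a factor tending to $1$ as $S'$ grows, except at vectors with non-stable reduction at some $v\notin S'$. The non-stable locus has codimension at least two. So the measure of this exceptional set tends to zero as $S'$ grows. Its upper density in boxes also tends to zero, by the Ekedahl--Poonen sieve \cite[Lemma 5.1]{Poonen} applied after restriction of scalars to $\Q$.

Finally, $Z$ pulls back to a thin subset of $V_\tau(K)$. Each of its finitely many pieces misses a fixed positive proportion of the residue classes at infinitely many primes \cite[Theorem 3.6.2]{Serre}. So it has density zero, and \eqref{eq:equi} follows.

By Step 2 we may pass to the limit under the integral in \eqref{eq:unfold}. As $[G_\tau]^1$ has volume $|\Pic G|$, we obtain
\[
\lim_{B\to\infty}\frac{\mathcal N_{\tau,\bt}(B)}B=\frac{|\Pic G|}N\,e^{-\deg(m_\bt)}\int_0^\infty\!\!\int F_w\,du\,dw=\frac{|\Pic G|}N\int\frac{f\,du}{e^{\deg(m_\bt)}q^c\,\Psi}.
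\]
On the support of $f$, the last denominator is $\prod_v\Phi_vh_v$. By the definitions of $f$ and $\mu_v$, the last integral is therefore $\omega_H(\cX_{\tau,\bt})$. Summing over $(\tau,\bt)$ gives \eqref{eq:main}.

Summing only over $\bt$ gives the same formula for the points with a fixed torsor $\tau$. Its constant is a convergent product of positive local volumes, and so it is positive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
Repeat the argument with $Z_1$ in place of $Z$, and with Proposition~\ref{prop:large} in place of Proposition~\ref{prop:count}(3). The exponent in \eqref{eq:tail} becomes $e(\gamma_v)-c(\gamma_v)-\eta_0\sqrt n$. As $e(\gamma)\le\dim G$, this is less than $-1$ for every $c\ge0$ once $n$ is large. The required size of $n$ depends only on $\fg'$.

A stable point with nontrivial stabilizer lies in $G\cdot V_a$ for some twisted sector $a$. These sets have codimension at least $\eta n-\dim G\geq 2$, so $\det V$ descends to the anticanonical class of $X$. They also lie in $\{\phi=0\}$, so $\cX\to X$ is an open immersion on the stable points with $\phi\ne0$. Taking $c=0$, and adding the complement of this open set to the thin set, gives the count on $X$. Any continuous adelic metric on $-K_X$ is obtained by enlarging $S$ and choosing the $h_v$.
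\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:northcott}]
Stable points have automorphism groups of bounded order, so we may use \eqref{eq:unfold} with $Z$ empty. Let $B\ge2$, and let $A$ denote a constant which may change from line to line. Only types with $\fq\ll B^A$ occur, and $1\ll y\ll B$ on the support of the integrand. There $V_{\lambda\ge-C_0}$ contains a stable vector, by Proposition~\ref{prop:RR}(2). So one of its weights has $\chi(\lambda')\le-\epsilon'|\lambda'|$, for a fixed $\epsilon'>0$. It follows that $|\lambda|\ll\log B$. By Proposition~\ref{prop:count}(1) and (2), the number of short stable vectors is $\ll B^A$, while $E\gg B^{-A}$. Hence the integrand is $\ll B^AE(g_1m_\bt)$, and Lemma~\ref{lem:mass} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:eszb}]
Up to local terms at $S$, an extension with sectors $\gamma_v$ has
\[
-\deg\pi_*\bar x^*V^\vee=\log H_0(x)+\sum_{v\notin S}\age_{V^\vee}(\gamma_v)\log q_v .
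\]
Choose $r$ by Lemma~\ref{lem:level}(2) with $M=V^\vee$. Then $\operatorname{Ht}_V$ is an anticanonical height with $c(\gamma)=\age_V(\gamma^{-1})$. Since $e(\gamma)=e(\gamma^{-1})$, the hypothesis is exactly \eqref{eq:range}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hyp}]
Let $V$ be the space of forms of degree $d$ and let $G=\GL_{k+1}/\bmu_d$, so that $\cX=\cX_{k,d}$. Smooth hypersurfaces are stable. The discriminant is irreducible, and its general member has a single node. For $k=1$ and $d\geq5$ this member is classically stable. For $k\ge2$ and $d\ge3$, a hypersurface with minimal exponent greater than $(k+1)/d$ is stable \cite{Park}, and a node has minimal exponent $k/2$. So $V\smallsetminus V^s$ has codimension at least two when $k(d-2)>2$.

Since $e(\gamma)\le\binom{k+1}2$, Theorem~\ref{thm:main} applies with $c=\kappa$ on all twisted sectors. A $G$-torsor over $K$ is a central simple algebra of degree $k+1$ and period dividing $d$, and period equals index over $K$. The last statement now follows from the end of the proof of Theorem~\ref{thm:main}.
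\end{proof}

\begin{thebibliography}{ESZB23}

\bibitem[Beh95]{Behrend} K.~Behrend, \emph{Semi-stability of reductive group schemes over curves}, Math. Ann. \textbf{301} (1995), 281--305.

\bibitem[Bha05]{Bhargava} M.~Bhargava, \emph{The density of discriminants of quartic rings and fields}, Ann. of Math. \textbf{162} (2005), 1031--1063.

\bibitem[BIS25]{BIS} D.~Bejleri, G.~Inchiostro and M.~Satriano, \emph{Root stack valuative criterion for good moduli spaces}, arXiv preprint, 2025.

\bibitem[Bos94]{Bost} J.-B.~Bost, \emph{Semi-stability and heights of cycles}, Invent. Math. \textbf{118} (1994), 223--253.

\bibitem[BSW26]{BSW} M.~Bhargava, A.~Shankar and X.~Wang, \emph{Geometry-of-numbers methods over global fields II: Coregular representations}, arXiv:2604.16978.

\bibitem[Che89]{Chernousov} V.~Chernousov, \emph{The Hasse principle for groups of type $E_8$}, Dokl. Akad. Nauk SSSR \textbf{306} (1989), 1059--1063.

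\bibitem[Dar21]{Darda} R.~Darda, \emph{Rational points of bounded height on weighted projective stacks}, arXiv:2106.10120.

\bibitem[DY22]{DY} R.~Darda and T.~Yasuda, \emph{The Batyrev--Manin conjecture for DM stacks}, arXiv:2207.03645.

\bibitem[DY23]{DYtoric} R.~Darda and T.~Yasuda, \emph{The Manin conjecture for toric stacks}, arXiv:2311.02012.

\bibitem[ESZB23]{ESZB} J.~Ellenberg, M.~Satriano and D.~Zureick-Brown, \emph{Heights on stacks and a generalized Batyrev--Manin--Malle conjecture}, Forum Math. Sigma \textbf{11} (2023), e14.

\bibitem[FMT89]{FMT} J.~Franke, Yu.~Manin and Yu.~Tschinkel, \emph{Rational points of bounded height on Fano varieties}, Invent. Math. \textbf{95} (1989), 421--435.

\bibitem[Gas97]{Gasbarri} C.~Gasbarri, \emph{Heights and geometric invariant theory}, arXiv:alg-geom/9701017.

\bibitem[GWZ20]{GWZ} M.~Groechenig, D.~Wyss and P.~Ziegler, \emph{Geometric stabilisation via $p$-adic integration}, J. Amer. Math. Soc. \textbf{33} (2020), 807--873.

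\bibitem[Hec82]{Heckman} G.~Heckman, \emph{Projections of orbits and asymptotic behavior of multiplicities for compact connected Lie groups}, Invent. Math. \textbf{67} (1982), 333--356.

\bibitem[Kem78]{Kempf} G.~Kempf, \emph{Instability in invariant theory}, Ann. of Math. \textbf{108} (1978), 299--316.

\bibitem[Kir84]{Kirwan} F.~Kirwan, \emph{Cohomology of quotients in symplectic and algebraic geometry}, Princeton University Press, 1984.

\bibitem[Kot84]{Kot84} R.~Kottwitz, \emph{Stable trace formula: cuspidal tempered terms}, Duke Math. J. \textbf{51} (1984), 611--650.

\bibitem[Kot86]{Kot86} R.~Kottwitz, \emph{Stable trace formula: elliptic singular terms}, Math. Ann. \textbf{275} (1986), 365--399.

\bibitem[Kot88]{Kot88} R.~Kottwitz, \emph{Tamagawa numbers}, Ann. of Math. \textbf{127} (1988), 629--646.

\bibitem[MT15]{MT} J.~Martens and M.~Thaddeus, \emph{Variations on a theme of Grothendieck}, arXiv:1210.8161.

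\bibitem[Par25]{Park} S.~G.~Park, \emph{The GIT stability and Hodge structures of hypersurfaces via minimal exponent}, arXiv:2510.14352.

\bibitem[Pey95]{Peyre} E.~Peyre, \emph{Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano}, Duke Math. J. \textbf{79} (1995), 101--218.

\bibitem[Poo03]{Poonen} B.~Poonen, \emph{Squarefree values of multivariable polynomials}, Duke Math. J. \textbf{118} (2003), 353--373.

\bibitem[RR84]{RR} S.~Ramanan and A.~Ramanathan, \emph{Some remarks on the instability flag}, Tohoku Math. J. \textbf{36} (1984), 269--291.

\bibitem[San81]{Sansuc} J.-J.~Sansuc, \emph{Groupe de Brauer et arithm\'etique des groupes alg\'ebriques lin\'eaires sur un corps de nombres}, J. Reine Angew. Math. \textbf{327} (1981), 12--80.

\bibitem[Ser92]{Serre} J.-P.~Serre, \emph{Topics in Galois theory}, Jones and Bartlett, 1992.

\bibitem[SGA3]{SGA3} M.~Demazure and A.~Grothendieck, \emph{Sch\'emas en groupes}, Lecture Notes in Math. 151--153, Springer, 1970.

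\bibitem[Stu76]{Stuhler} U.~Stuhler, \emph{Eine Bemerkung zur Reduktionstheorie quadratischer Formen}, Arch. Math. \textbf{27} (1976), 604--610.

\end{thebibliography}

\end{document}
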